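\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Gap}{Gap}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumo}{\sum\nolimits^{0}}
\newcommand{\sumt}{\sum\nolimits^{\tau}}

\begin{document}

\title{Pointwise Convergence of the Bilinear Hilbert and Ergodic Averages Defined by Two Commuting $L^{p}$-Isometries}
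\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Berkson and Demeter proved the a.e.\ convergence of the bilinear ergodic and Hilbert averages formed from a Lebesgue space isometry $U$ and its inverse. We replace $U^{-1}$ by any isometry $V$ of the same kind that commutes with $U$. For $1<p_1,p_2<\infty$, both families of averages converge a.e.\ on $L^{p_1}\times L^{p_2}$, for all such pairs, if and only if $p_1^{-1}+p_2^{-1}\le1$. We prove $r$-variation inequalities for every $r>2$ in the open range, and weak type maximal inequalities on its boundary line. In particular, the double ergodic averages of two commuting measure-preserving transformations converge a.e. The continuous variable version gives the same estimates for the triangular Hilbert transform.
\end{abstract}

\section{Introduction}

Let $(\Omega,\mu)$ be a sigma-finite measure space, and let $\mathcal A(\mu)$ be the algebra of complex measurable functions on $\Omega$, modulo null functions. We study the following averages.

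\begin{definition}
A linear bijection $U$ of $\mathcal A(\mu)$ is \emph{admissible} if $U$ and $U^{-1}$ preserve a.e.\ limits of sequences, and $U$ maps $L^p(\mu)$ isometrically onto itself for $0<p\le\infty$. For admissible $U,V$ and $N\in\mathbb N$, put
\[
A_N(f,g)=\frac1N\sum_{n=0}^{N-1}(U^nf)(V^ng),\qquad
H_N(f,g)=\sum_{0<|n|\le N}\frac{(U^nf)(V^ng)}{n}.
\]
The \emph{$r$-variation} $\mathcal V_r(a_N)$ of a family of numbers is the supremum of $(\sum_i|a_{N_i}-a_{N_{i-1}}|^r)^{1/r}$ over all finite increasing sequences $N_i$.
\end{definition}

Throughout, $1<p_1,p_2<\infty$ and $1/p_3=1/p_1+1/p_2$. Our starting point is Theorem 3 of Berkson and Demeter \cite{BD}, which extends the double recurrence theorems of Bourgain \cite{Bou} and Demeter \cite{Dem}.

\begin{theorem}\label{old}
Let $U$ be admissible, $V=U^{-1}$, and $p_3>2/3$. If $f\in L^{p_1}(\mu)$ and $g\in L^{p_2}(\mu)$, then $A_N(f,g)$ and $H_N(f,g)$ converge a.e.\ and in $L^{p_3}(\mu)$.
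\end{theorem}

Our main result removes the hypothesis $V=U^{-1}$ and determines the exponents for which this can be done. Its continuous variable form is Theorem \ref{cont}.

\begin{theorem}\label{main}
Let $U$ and $V$ be admissible, with $UV=VU$. If $p_3\ge1$, $f\in L^{p_1}(\mu)$ and $g\in L^{p_2}(\mu)$, then $A_N(f,g)$ and $H_N(f,g)$ converge $\mu$-a.e. More precisely:
\begin{enumerate}
\item[(a)] If $p_3>1$, both sequences also converge in $L^{p_3}(\mu)$, and for every $r>2$,
\[
\|\mathcal V_r(A_N(f,g))\|_{p_3}+\|\mathcal V_r(H_N(f,g))\|_{p_3}\le C_{p_1,p_2,r}\|f\|_{p_1}\|g\|_{p_2}.
\]
\item[(b)] If $p_3=1$, then
\[
\Big\|\sup_N\big(|A_N(f,g)|+|H_N(f,g)|\big)\Big\|_{L^{1,\infty}(\mu)}\le C_{p_1}\|f\|_{p_1}\|g\|_{p_2}.
\]
\item[(c)] If $p_3<1$, there are a probability space, commuting admissible $U,V$, and $f\in L^{p_1}$, $g\in L^{p_2}$ for which both sequences diverge a.e.
\end{enumerate}
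\end{theorem}

The proof occupies \S\S\ref{back}--\ref{pf}. For point transformations, sigma-finiteness is not needed.

\begin{corollary}\label{cor}
Let $T,S$ be commuting invertible measure-preserving transformations of any measure space. If $p_3\ge1$, $f\in L^{p_1}$ and $g\in L^{p_2}$, then
\[
\frac1N\sum_{n=0}^{N-1}f(T^nx)g(S^nx)\quad\text{and}\quad\sum_{0<|n|\le N}\frac{f(T^nx)g(S^nx)}n
\]
converge for almost every $x$.
\end{corollary}

\begin{proof}
The union of the sets $T^mS^n\{f\ne0\}$, $m,n\in\Z$, is invariant and sigma-finite, and both sums vanish off it. Apply Theorem \ref{main} on this set.
\end{proof}

\begin{remark}\rm
For $V=U^{-1}$, much has been added to Theorem \ref{old}. Variation inequalities for the ergodic averages were found by Do, Oberlin and Palsson \cite{DOP}, and in the sharp range $r>2$ by Becker and Durcik \cite{BeD}. Zeng and Fan \cite{ZF} treat the bilinear Hilbert transform for $r>2$ and $p_3>2/3$. The bilinear maximal function and the bilinear Hilbert transform are now known to be bounded for $p_3>1/2$ \cite{AG1,AG2,CYYZ}. We add nothing to this special case when $p_3<1$; by (c), no theorem about general pairs can reach that range.

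For two commuting transformations, norm convergence of the ergodic averages is due to Conze and Lesigne \cite{CL}, and norm variation was estimated in \cite{DKST}. Their a.e.\ convergence is Question 6.1 of Demeter and Thiele \cite{DT}, and we know of no earlier general answer. The closest results concern the Euclidean model of $H_N$, the triangular Hilbert transform. OpenAI \cite{OA1,OA2} proved maximal and $r$-variation estimates, $r>2$, for $p_1=p_2=3$. Li, Liu, Wang and Wu \cite{LLWW} then bounded the transform itself for all $p_3>1$, and its maximal truncation for $p_1,p_2>2$. Theorem \ref{main} goes beyond these statements in four respects. It covers the ergodic averages, maximal truncations with $\min(p_1,p_2)\le2$, variation away from the point $(3,3)$, and the line $p_3=1$. On that line we prove maximal estimates only, not variational ones.
\end{remark}

Our method builds on \cite{OA1,OA2}, which in turn develop the telescoping arguments of Kova\v c \cite{Kov} and others. From \cite{OA1,OA2} we take the localization of the form into cyclic traces, the telescoping of an energy attached to two adjacent matrices with one-matrix corrections, and the grouping of a trace by its largest singular value. We also take the idea of paying for pointwise truncations by jumps of the energy, which leads to a $\sqrt n$ bound for $n$ increments. The density decomposition is fiberwise, as in Bernicot \cite{Ber}, and logarithmic bounds for shifted kernels are used as in \cite{BeD}. We add logarithmic and resolvent energies, a Rademacher--Menshov type splitting of the truncations (Lemma \ref{lazy}), and weighted fibers for the endpoint. No result of these papers is assumed. We know \cite{LLWW} only from its abstract, and its method may overlap with Proposition \ref{B}.

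In \S\ref{back} we collect background material. The energy estimates are proved in \S\ref{energy}. They are converted into variation and maximal estimates on $\Z^2$, and transferred to $\Omega$, in \S\ref{pf}. One-parameter groups are treated in \S\ref{flows}.

We write $\chi$ for characteristic functions and $\langle s\rangle=1+|s|$. The letters $C,c$ denote positive constants depending only on their subscripts and, in \S\ref{pf}, on the exponents. For operators, $\one$ is the identity, $\|\cdot\|$ the operator norm, and $\|\cdot\|_2$ the Hilbert--Schmidt norm.

\section{Background Material}\label{back}

The structure of admissible operators goes back to Lamperti \cite{Lam}. We use it in the form given by Proposition 6 and Remark 7 of \cite{BD}.

\begin{proposition}\label{lamperti}
If $W$ is admissible, then $Wf=\vartheta\,\Phi(f)$, where $|\vartheta|=1$ and $\Phi$ is an algebra automorphism of $\mathcal A(\mu)$. The map $\Phi$ preserves distribution functions, and commutes with finite suprema of real functions and with $f\mapsto|f|^\alpha$ for $\alpha>0$.
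\end{proposition}

We next record some facts about matrices. If $Z$ is Hermitian, then $\tr(ZPZQ)$ is nonnegative and increasing in each of $P,Q\ge0$. For $T\ge0$ put
\[
\phi(T)=\tr\big(T-\log(\one+T)\big)\ge0,\qquad P(T)=T(\one+T)^{-1}.
\]
Inversion reverses order, so $P$ is increasing. Also $P(T)\le\one$, $P(T)\le T$, and $P(aT)\le aP(T)$ for $a\ge1$. The first and second derivatives of $\phi$ in a Hermitian direction $Z$ are $\tr(P(T)Z)$ and
\[
Q_T(Z)=\tr\big(Z(\one+T)^{-1}Z(\one+T)^{-1}\big).
\]
Thus $\phi$ is convex, and the quadratic form $Q_T$ decreases as $T$ increases. For a triple $T_i$, $i\in\{-1,0,1\}$, let $\E$ denote the average over $i$, and put $\overline T=\E T_i$. For any function $e$, put $\Gap e(T_i)=\E e(T_i)-e(\overline T)$.

\begin{lemma}\label{gap}
For triples of positive semidefinite matrices,
\begin{gather}
\Gap\phi(T_i)\ge\tfrac1{18}\E\,Q_{\overline T}(T_i-\overline T),\label{g1}\\
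0\le\Gap\phi(A_i+B_i)\le2\Gap\phi(A_i)+2\Gap\phi(B_i).\label{g2}
\end{gather}
\end{lemma}

\begin{proof}
By Taylor's formula,
\[
\Gap\phi(T_i)=\E\int_0^1(1-s)\,Q_{\overline T+s(T_i-\overline T)}(T_i-\overline T)\,ds.
\]
Since $T_i\le3\overline T$, we obtain (\ref{g1}). For (\ref{g2}), use $Q_{A+B}(Z+Z')\le2Q_A(Z)+2Q_B(Z')$ under the integral.
\end{proof}

A \emph{weight} is a finitely supported probability density $w$ on $\Z$, and $w^\xi=w(\cdot-\xi)$. Let $u_k$ be uniform on $\{|t|<3^k/2\}$, and let $\kappa_k$ be uniform on $\{0,\pm3^{k-1}\}$. For $k\ge1$ we have $u_k=u_{k-1}*\kappa_k$, and we put
\[
h_k=\tfrac13\big(u_{k-1}-u_{k-1}(\cdot-3^{k-1})\big),\qquad\theta_k=h_k*h_k*h_k.
\]
Then $|h_k|\le u_k$ and $\|\theta_k\|_1\le1$. Let $\mathcal W_k$ be the convex hull of the translates of $u_{k-1}$. The \emph{triadic intervals of level $k$} are the sets $\Z\cap[m3^k,(m+1)3^k)$, $m\in\Z$.

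A \emph{fibered line} is a measure space $\X=\Z\times\mathcal M$, where $\Z$ has counting measure and $\mathcal M$ is a countable set whose points have finite positive masses. Intervals and functions on $\Z$ are lifted to $\X$ through the first coordinate, and sums such as $x_0+x_1+x_2$ refer to first coordinates. The measure of a set $E$ is written $|E|$. Except in the proof of the weak type estimate, one may take $\mathcal M$ to be a single point of mass one.

A function $X(x,y)$ on a product $\X\times\X'$ has \emph{density at most $\delta$ in $x$ at level $k$} if $\int_I|X(x,y)|\,dx\le\delta3^k$ for all $y$ and all triadic $I$ of level $k$. If this holds at level $k$ or at level $k-1$, then
\begin{equation}\label{dens}
\int|X(x,y)|\,w(x)\,dx\le6\delta\qquad(w\in\mathcal W_k).
\end{equation}
For a finite set $E\subset\X\times\X'$ and $(x,y)\in E$, let
\[
m_k(x,y)=\sup3^{-j}\,|\{x'\in I:(x',y)\in E\}|,
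\]
where $I\ni x$ runs over the triadic intervals of levels $j\ge k$. Define $m_k'$ in the same way in the second variable. The sets $E^{(k)}=E\cap\{m_k\le1,\ m_k'\le1\}$ increase with $k$, and $\chi_{E^{(k)}}$ has density at most $1$ in each variable at level $k$. For one-point fibers of mass one, $E^{(k)}=E$.

\begin{definition}
An \emph{array on $E$} is a sequence of functions $X=(X_k)_{k\ge0}$ with $X_0=0$ and $|X_k|\le\chi_{E^{(k)}}$. For any sequence of functions we put $\var X=\sum_{k\ge1}\|X_k-X_{k-1}\|_{L^1}$.
\end{definition}

We write $X_k[w,\alpha]$ for the integral operator with kernel $w(x)^{1/2}X_k(x,y)\alpha(y)^{1/2}$. Since supports are finite, all operators may be regarded as finite matrices.

The entries of an array may change one at a time. The next lemma splits it into pieces which change only on a controlled family of intervals, and a remainder of small density.

\begin{lemma}\label{lazy}
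Let $X$ be an array on $E$, and let $L\ge1$. Then $X=\sum_{j=0}^LX^j$, where $X^j_0=0$, $|X_k^j|\le2\chi_{E^{(k)}}$, $\var X^j\le2\var X$, and $X_k^j$ has density at most $2^{1-j}$ in $x$ at level $k$. For $j<L$, the function $(X^j_k-X^j_{k-1})(\cdot,y)$ is supported in a union of $n_j(k,y)$ triadic intervals of level $k$, where
\begin{equation}\label{updates}
\sum_k3^k\int n_j(k,y)\,dy\le3\cdot2^j\var X.
\end{equation}
\end{lemma}

\begin{proof}
Put $G^0=0$. For $j\ge1$, let $G^j_0=0$, and define $G^j_k$ on each set $I\times\{y\}$, with $I$ triadic of level $k$, as follows. If $\int_I|X_k-G^j_{k-1}|\,dx>2^{-j}3^k$, we \emph{update} by putting $G^j_k=X_k$ there. Otherwise we put $G^j_k=G^j_{k-1}$.

For every $j\ge0$, the difference $X_k-G_k^j$ has density at most $2^{-j}$ in $x$ at level $k$. At each point the values $G_k^j$ run through a subsequence of the values $X_k$, with repetitions. Hence $|G^j_k|\le\chi_{E^{(k)}}$ and $\var G^j\le\var X$. An update changes $G^j(\cdot,y)$ by more than $2^{-j}3^k$ in $L^1$. So the total length of the updated intervals, integrated in $y$, is at most $2^j\var X$. Take $X^j=G^{j+1}-G^j$ for $j<L$, and $X^L=X-G^L$.
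\end{proof}

\section{Discrete Energy Estimates}\label{energy}

The goal of this section is Theorem \ref{model}. Fix an integer $l\ge2$ and integers $\tau_k$ with $|\tau_k|\le3^{k+l}$. The symbols $\sumo$ and $\sumt$ denote summation over $k\ge1$ and $\xi\in\Z^3$, subject to $\xi_0+\xi_1+\xi_2=0$ and to $\xi_0+\xi_1+\xi_2=\tau_k$, respectively.

We absorb the shifts $\tau_k$ into a sequence of symmetric weights. Put
\[
\nu_j=(1-\tfrac1l)\chi_{\{0\}}+\tfrac1{2l}(\chi_{\{\tau_j\}}+\chi_{\{-\tau_j\}}),\qquad
v_k=u_k*u_{k+2}*\nu_1*\dots*\nu_k.
\]
Then $v_k=v_{k-1}*\kappa_k*\gamma_k$, where $\gamma_k=\kappa_{k+2}*\nu_k$ is symmetric. Moreover,
\begin{equation}\label{dom}
u_k^s\le50\,l\,v_k\qquad(s=0\text{ or }s=\tau_k).
\end{equation}
To see this, take independent steps with laws $\nu_j$. With probability at least $1/(2el)$, step $k$ equals $s$ and the steps $k-l<j<k$ vanish. The remaining steps add up to at most $\frac323^k$ in modulus, while $u_k*u_{k+2}=3^{-k-2}$ on $[-4\cdot3^k,4\cdot3^k]$.

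\begin{lemma}\label{tel}
Let $e_0=0$. For $k\ge1$, let $e_k(w,\alpha,\beta)\ge0$ be defined on $\mathcal W_k^3$, continuous on line segments, and convex in $w$. Assume that $e_k(w^{\xi_0},\alpha^{\xi_1},\beta^{\xi_2})\ne0$ for only finitely many $\xi$ with a given sum. Assume also that
\begin{equation}\label{H}
\Gap e_k(w,\alpha_i,\beta_{\pi i})\le\tfrac43\Gap e_k(w,\alpha_i,\beta_i)
\end{equation}
for all $w$, all triples $\alpha_i,\beta_i$, and all permutations $\pi$. Then
\begin{equation}\label{telescope}
\sumo\Gap e_k\big(u_{k-1}^{\xi_0+i3^{k-1}},v_k^{\xi_1},v_k^{\xi_2}\big)\le\sumo|e_k-e_{k-1}|\big(u_{k-1}^{\xi_0},v_{k-1}^{\xi_1},v_{k-1}^{\xi_2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Taking $\pi$ to be the identity shows that the gaps in (\ref{H}) are nonnegative. By continuity, $e_k$ is jointly convex in $(\alpha,\beta)$. Put
\[
\mathcal E_k(w,v,s)=\sum_{\xi_0+\xi_1+\xi_2=s}e_k(w^{\xi_0},v^{\xi_1},v^{\xi_2}).
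\]
If $\gamma$ is a symmetric weight, then $((v*\gamma)^{\xi_1},(v*\gamma)^{\xi_2})$ is the $\gamma$-average over $\eta$ of the pairs $(v^{\xi_1+\eta},v^{\xi_2-\eta})$. Hence $\mathcal E_k(w,v*\gamma,s)\le\mathcal E_k(w,v,s)$.

Fix $k$, let $t=3^{k-1}$, and write $f(s)=\mathcal E_k(u_{k-1},v_{k-1},s)$ and $g(s)=\mathcal E_k(u_{k-1},v_{k-1}*\kappa_k,s)$. Thus $g\le f$. Apply (\ref{H}) with $\alpha_i=v_{k-1}^{\xi_1+it}$, $\beta_i=v_{k-1}^{\xi_2-it}$, and the transposition $\pi$ of $0$ and $1$. Since $i-\pi i$ runs through $-1,0,1$, summation over $\xi$ gives
\[
\E f(it)-g(0)\le\tfrac43\big(f(0)-g(0)\big).
\]
It follows that $\E g(it)\le\E f(it)-\frac13(f(0)-g(0))\le f(0)$. If $\Delta_k$ is the contribution of $k$ to the left side of (\ref{telescope}), then
\[
\Delta_k+\mathcal E_k(u_k,v_k,0)=\E\,\mathcal E_k(u_{k-1},v_k,it)\le\E g(it)\le\mathcal E_k(u_{k-1},v_{k-1},0).
\]
Replace $\mathcal E_k$ by $\mathcal E_{k-1}$ on the right, at the cost shown in (\ref{telescope}), and sum over $k$.
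\end{proof}

We call the right side of (\ref{telescope}) the \emph{cost}. In the next two propositions, $X$ and $Y$ are arrays on subsets of $\X\times\X'$ and $\X\times\X''$. Given $k$ and $\xi$, put
\[
\mathsf X=X_k[u_k^{\xi_0},u_k^{\xi_1}],\qquad\mathsf Y=Y_k[u_k^{\xi_0},u_k^{\xi_2}].
\]
Let $\D$ be multiplication by $h_k^{\xi_0}/u_k^{\xi_0}$ on $L^2(\X)$, with $0/0=0$. It is a Hermitian contraction. The weights $w_i=u_{k-1}^{\xi_0+i3^{k-1}}$ have mean $\overline w=u_k^{\xi_0}$, and $h_k^{\xi_0}=\frac13(w_0-w_1)$. Hence every nonnegative quadratic form $q$ satisfies
\begin{equation}\label{quad}
\E\,q(w_i-\overline w)\ge q(h_k^{\xi_0})=q(\overline w^{1/2}\D\,\overline w^{1/2}).
\end{equation}

\begin{proposition}\label{A}
Let $M\ge2$ and $0\le a,b\le M$, and put $P=P(a\mathsf X\mathsf X^*+b\mathsf Y\mathsf Y^*)$. Then
\[
\sumt\tr(\D P\D P)\le Cl^2(\log M)^3(a\var X+b\var Y).
\]
\end{proposition}

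\begin{proof}
Let $L$ be the least positive integer with $LM\le2^L$, and split $X$ and $Y$ by Lemma \ref{lazy}. Let $A^\circ\ge0$ be the operator with kernel
\[
a\sum_{j=0}^L\int X^j_k(x,y)\overline{X^j_k(x',y)}\,\alpha(y)\,dy.
\]
Define $B^\circ$ in the same way from $b,Y,\beta$. Put $A=w^{1/2}A^\circ w^{1/2}$, $B=w^{1/2}B^\circ w^{1/2}$, and
\[
e_k=\phi(A+B)+6\phi(A)+6\phi(B).
\]

\emph{Gaps.} The matrices $A$ and $B$ are linear in $\alpha$ and $\beta$. By (\ref{g2}), the left side of (\ref{H}) lies between $6G$ and $8G$ for every $\pi$, where $G=\Gap\phi(A_i)+\Gap\phi(B_i)$. This proves (\ref{H}).

For $T^\circ\ge0$ and $Z=w^{1/2}(T^\circ)^{1/2}$ we have $\phi(ZZ^*)=\phi(Z^*Z)$, and $Z^*Z$ is linear in $w$. So each term of $e_k$ is convex in $w$. Take $T^\circ=A^\circ+B^\circ$ and $w=\overline w$. By (\ref{g1}), (\ref{quad}), and the identity $Z(\one+Z^*Z)^{-1}Z^*=P(ZZ^*)$, the gap on the left of (\ref{telescope}) is at least
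\[
c\,Q_{Z^*Z}(Z^*\D Z)=c\tr\big(\D P(A+B)\D P(A+B)\big).
\]
Suppose that $\xi_0+\xi_1+\xi_2=\tau_k$, and use the weights $(u_k^{\xi_0},v_k^{\xi_1},v_k^{\xi_2-\tau_k})$. By (\ref{dom}) and Cauchy--Schwarz in $j$,
\begin{equation}\label{compare}
a\mathsf X\mathsf X^*\le ClL\,A,\qquad b\mathsf Y\mathsf Y^*\le ClL\,B.
\end{equation}
Hence $P\le ClL\,P(A+B)$. It now suffices to show that the cost of each of $\phi(A+B)$, $\phi(A)$, $\phi(B)$ is at most
\begin{equation}\label{cost}
CL(a\var X+b\var Y).
\end{equation}

\emph{Cost.} Move every $X^j$ and $Y^j$ linearly from its value at $k-1$ to its value at $k$, and denote derivatives along this path by dots. Let $T$ be one of $A+B,A,B$. The derivative of $\phi(T)$ is a sum of terms
\begin{equation}\label{deriv}
2a\,\mathrm{Re}\int\big\langle P(T)w^{1/2}X^j(\cdot,y),\,w^{1/2}\dot X^j(\cdot,y)\big\rangle\,\alpha(y)\,dy
\end{equation}
and of similar terms with $Y^j$. Here $w=u_{k-1}^{\xi_0}$ and $\alpha=v_{k-1}^{\xi_1}$. We sum over $(\xi_0,\xi_1)\in\Z^2$, using $\sum_{\xi_1}\alpha(y)=1$.

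For $j<L$, the inner product is at most $C2^{-j}$ in modulus, by $P(T)\le\one$, (\ref{dens}) and Cauchy--Schwarz. It vanishes for all but $2\cdot3^kn_j(k,y)$ values of $\xi_0$. By (\ref{updates}), the total contribution of this $j$ is at most $Ca\var X$.

For $j=L$ we use $0\le P(T)\le T$. By (\ref{dens}) in the second variable, the kernels satisfy
\[
|P(T)(x,x')|\le\big(T(x,x)T(x',x')\big)^{1/2}\le CLM\big(w(x)w(x')\big)^{1/2}.
\]
So the inner product is at most $CLM2^{-L}\int|\dot X^L(x,y)|w(x)\,dx$. The total is again at most $Ca\var X$. This proves (\ref{cost}).
\end{proof}

The second estimate gains a factor when $X$ has small density in both variables.

\begin{proposition}\label{B}
Suppose that, for every $k$, the function $X_k$ has density at most $\delta$ in $x$ and at most $\delta'$ in $y$ at level $k$, where $0<\delta,\delta'\le1$. Then for $\eps>0$,
\[
\sumt\|\mathsf X^*\D\mathsf Y\|_2^2\le C_\eps l^2\delta^{1-\eps}(\var X+\delta'\var Y).
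\]
\end{proposition}

\begin{proof}
Define $L$, $B^\circ$ and $B$ as in the preceding proof, with $b=1$ and $M=2/\delta$. Schur's test gives $\|B\|\le C\sum_j2^{-j}\le C$. This time we do not split $X$. Let $A^\circ$ have kernel
\[
\frac1{72\delta\delta'}\int X_k(x,y)\overline{X_k(x',y)}\,\alpha(y)\,dy,
\]
and put $A=w^{1/2}A^\circ w^{1/2}$. By (\ref{dens}), $\int|A^\circ(x,x')|w(x')\,dx'\le\frac12$. Thus $0\le A\le\frac12\one$. For $0<z\le1$, the Neumann series shows that $R=R_z=(\one-zA)^{-1}$ satisfies
\begin{equation}\label{neumann}
|f|\le w^{1/2}\ \Longrightarrow\ |Rf|\le2w^{1/2}.
\end{equation}
These facts remain true on the linear path from $X_{k-1}$ to $X_k$. Let $\lambda$ run over the numbers $2^j\delta$, $j\ge0$, that are less than $2$. There are at most $CL$ of them. With an absolute constant $C_0$ to be chosen, put
\[
\psi(B)=\sum_\lambda\lambda\,\phi(B/\lambda),\qquad e_k=\tr(BR)+\delta\tr(R-\one)+C_0\psi(B).
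\]

\emph{Verification of (\ref{H}).} Put $R_i=(\one-zA_i)^{-1}$, $R=(\one-z\overline A)^{-1}$, $Z_i=R_i-R$, and $B_i'=B_i-\overline B$. The left side of (\ref{H}) equals $G_1+C_0G_2+\E\tr(B'_{\pi i}Z_i)$, where
\[
G_1=\tr\big((\overline B+\delta\one)(\E R_i-R)\big),\qquad G_2=\Gap\psi(B_i).
\]
Since $\E R_i^{-1}=R^{-1}$, we have $\E R_i-R=\E Z_iR_i^{-1}Z_i\ge\frac12\E Z_i^2$. In an orthonormal eigenbasis of $\overline B$, with eigenvalues $b_m$, this and (\ref{g1}) give
\begin{align*}
G_1&\ge\tfrac14\E\sum_{m,n}(b_m+b_n+2\delta)|(Z_i)_{mn}|^2,\\
G_2&\ge\tfrac1{18}\E\sum_{m,n}\sum_\lambda\frac{\lambda|(B_i')_{mn}|^2}{(\lambda+b_m)(\lambda+b_n)}\ge c\,\E\sum_{m,n}\frac{|(B_i')_{mn}|^2}{b_m+b_n+2\delta}.
\end{align*}
In the last step we kept one $\lambda$ comparable to $b_m+b_n+2\delta$. Therefore
\[
|\E\tr(B'_{\pi i}Z_i)|\le C(G_1G_2)^{1/2}\le\tfrac17(G_1+C_0G_2)
\]
when $C_0$ is large. This proves (\ref{H}).

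\emph{The gap in $w$.} Put $Z=(zw)^{1/2}(A^\circ)^{1/2}$. The matrices $S=Z^*Z$ and $F=Z^*w^{1/2}(B^\circ)^{1/2}$ are linear in $w$, and $R=\one+Z(\one-S)^{-1}Z^*$. Hence
\[
\tr(BR)=\tr B+\tr F^*(\one-S)^{-1}F,\qquad\tr(R-\one)=\tr\big((\one-S)^{-1}-\one\big).
\]
For any triples with $0\le S_i\le\frac12\one$, put $\Theta=(\one-\overline S)^{-1}\overline F$. Expanding the square shows that
\begin{align*}
\Gap\tr F_i^*(\one-S_i)^{-1}F_i&=\E\big\|(\one-S_i)^{-1/2}\big(F_i-(\one-S_i)\Theta\big)\big\|_2^2\\
&\ge\E\big\|(F_i-\overline F)+(S_i-\overline S)\Theta\big\|_2^2.
\end{align*}
We use this for our $F$, and also for the constant $F=\one$. It shows that $e_k$ is convex in $w$. In the direction $h_k^{\xi_0}$, the linear expression in the last norm equals $Z^*\D Rw^{1/2}(B^\circ)^{1/2}$ in the first case and $Z^*\D Z(\one-S)^{-1}$ in the second. By (\ref{quad}), the gap on the left of (\ref{telescope}) is at least
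\begin{equation}\label{diss}
z\|A^{1/2}\D R_zB^{1/2}\|_2^2+\delta z^2\|A^{1/2}\D A^{1/2}\|_2^2.
\end{equation}

\emph{Cost.} By (\ref{cost}), the cost of $\psi(B)$ is at most $CL^2\var Y$. Along the linear path, the derivative of the other two terms is
\[
\tr(\dot BR)+z\tr(\dot ARBR)+\delta z\tr(\dot AR^2).
\]
Write the first and third traces as in (\ref{deriv}) and use (\ref{neumann}). These two terms are at most $C\sum_j\iint|\dot Y^j|w\beta$ and $(C/\delta')\iint|\dot X|w\alpha$. The kernel of $B$ is bounded by $CL(w(x)w(x'))^{1/2}$, and by (\ref{neumann}) so is that of $RBR$. The middle term is therefore at most
\[
CL\iint|\dot A^\circ(x,x')|w(x)w(x')\,dx\,dx'\le\frac{CL}{\delta'}\iint|\dot X|w\alpha.
\]
So the cost is at most $\Gamma=CL^2(\var Y+\var X/\delta')$.

\emph{Removal of the resolvent.} By Lemma \ref{tel} and (\ref{diss}),
\[
\sumo\|A^{1/2}\D R_zB^{1/2}\|_2^2\le\Gamma/z,\qquad\sumo\|A^{1/2}\D A^{1/2}\|_2^2\le\Gamma/\delta.
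\]
Fix an integer $m\ge1$, and let $z=\delta^{1/(2m)}/m$. For $0\le x\le\frac12$, the finite difference $\sum_{j=0}^m(-1)^j\binom mj(1-jzx)^{-1}$ is at most $C_m(zx)^m$ in modulus. Hence
\[
\one=\sum_{j=1}^m(-1)^{j+1}\binom mjR_{jz}+A^{1/2}R',\qquad\|R'\|\le C_mz^m.
\]
Since $\|B\|\le C$, it follows that
\[
\sumo\|A^{1/2}\D B^{1/2}\|_2^2\le C_m\Gamma(z^{-1}+z^{2m}/\delta)\le C_m\Gamma\delta^{-1/(2m)}.
\]
As in (\ref{compare}), $\mathsf X\mathsf X^*\le Cl\delta\delta'A$ and $\mathsf Y\mathsf Y^*\le ClLB$. Thus
\[
\|\mathsf X^*\D\mathsf Y\|_2^2=\tr(\D\mathsf X\mathsf X^*\D\mathsf Y\mathsf Y^*)\le Cl^2L\delta\delta'\|A^{1/2}\D B^{1/2}\|_2^2.
\]
Since $L\le C\log(2/\delta)$, taking $m$ large completes the proof.
\end{proof}

We now combine the two propositions. Indices $v$ are taken modulo $3$.

\begin{theorem}\label{model}
Let $\X_0,\X_1,\X_2$ be fibered lines, and let $F^v$ be an array on $E_v\subset\X_v\times\X_{v+1}$. Suppose that $\sum_k|F^v_k-F^v_{k-1}|\le n_v$ at every point, where $n_v\ge1$. Put
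\[
\Lambda_k=\iiint F_k^0(x_0,x_1)F_k^1(x_1,x_2)F_k^2(x_2,x_0)\,\theta_k(x_0+x_1+x_2-\tau_k)\,dx_0\,dx_1\,dx_2.
\]
Then for $0<\eps<1$,
\[
\sum_{k\ge1}|\Lambda_k|\le C_\eps l^3(n_0n_1n_2)^{1/2}\big(\min_v|E_v|\big)^{1-\eps}\big(\max_v|E_v|\big)^\eps.
\]
\end{theorem}

\begin{proof}
By cyclic symmetry we may assume that $\mathfrak m=|E_0|>0$ is the smallest measure. Let $\varkappa\mathfrak m$ be the largest.

\emph{Step 1: densities.} At each point of $E_0^{(k)}$, round $\max(m_k,1/\varkappa)$ up to a power $\delta_1$ of $1/3$, and round $\max(m_k',1/\varkappa)$ up to such a power $\delta_0$. Split $F^0$ according to $(\delta_0,\delta_1)$. There are at most $C\log^2(2\varkappa)$ pieces, so it suffices to treat one, which we again call $F^0$. Since $m_k$ and $m_k'$ decrease in $k$, a point belongs to this piece for an interval of values of $k$. Hence $\var F^0\le3n_0\mathfrak m$. At level $k$, the function $F_k^0$ has density at most $\delta_1$ in $x_0$ and at most $\delta_0$ in $x_1$.

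We claim that $F^1$ can be restricted to a fixed set of measure at most $Cl\mathfrak m/\delta_1$ without changing any $\Lambda_k$. If $\delta_1<3/\varkappa$, the set $E_1$ will do. Otherwise $m_k>\delta_1/3$ on the support of $F_k^0$. For each $x_1$, consider the maximal triadic intervals $I$ over which the section of $E_0$ has measure greater than $\delta_1/3$ times the length of $I$. Their total length, integrated in $x_1$, is at most $3\mathfrak m/\delta_1$.

Where the integrand of $\Lambda_k$ is nonzero, $x_0$ lies in such an $I$, of level $j\ge k$. Also $(x_1,x_2)\in E_1^{(j)}$, and $x_2$ is within $2\cdot3^j$ of $\tau_k-x_1-I$. We have $|\tau_k|\le3^j$ for $k\le j-l$. So as $k$ runs from $1$ to $j$, these values of $x_2$ are covered by $Cl$ triadic intervals of level $j$. Over each of them the section of $E_1^{(j)}$ has measure at most $3^j$. This proves the claim.

The same argument applies to $F^2$, with $\delta_0$. Put $\lambda_0^2=1/n_0$, $\lambda_1^2=\delta_1/n_1$ and $\lambda_2^2=\delta_0/n_2$. After the two restrictions,
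\begin{equation}\label{bal}
\lambda_v^2\var F^v\le Cl\mathfrak m\qquad(v=0,1,2).
\end{equation}

\emph{Step 2: traces.} Let $W_v=\lambda_vF^v_k[u_k^{\xi_v},u_k^{\xi_{v+1}}]$, and let $\D_v$ be multiplication by $h_k^{\xi_v}/u_k^{\xi_v}$. Since $\theta_k=h_k*h_k*h_k$,
\[
\lambda_0\lambda_1\lambda_2\Lambda_k=\sum_{\xi_0+\xi_1+\xi_2=\tau_k}\tr(\D_0W_0\D_1W_1\D_2W_2).
\]
Schur's test gives $\|W_v\|\le6$ and $\|W_0\|\le\sigma_0$, where $\sigma_0=6(\delta_0\delta_1)^{1/2}\ge6/\varkappa$. For $\sigma>0$ put
\[
P_v=P\big(\sigma^{-2}(W_vW_v^*+W_{v-1}^*W_{v-1})\big),\qquad J_v(\sigma)=\sigma^2\tr(\D_vP_v\D_vP_v).
\]
Propositions \ref{A} and \ref{B}, with (\ref{bal}), give
\begin{gather}
\sumt J_v(\sigma)\le Cl^3\mathfrak m\log^3(2+1/\sigma),\label{J}\\
\sumt\big(\|W_0\D_1W_1\|_2^2+\|W_2\D_0W_0\|_2^2\big)\le C_\eps l^3\mathfrak m\,\varkappa^\eps\sigma_0^2.\label{O}
\end{gather}
In (\ref{O}) we used $(\delta,\delta')=(\delta_0,\delta_1)$ for the first term and $(\delta_1,\delta_0)$ for the second.

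\emph{Step 3: singular values.} Write $W_v=\sum_\sigma W_v^\sigma$, where $\sigma\in\sigma_02^{\Z}$, $\sigma\le12$, and $W_v^\sigma$ is the part of the singular value decomposition with singular values in $(\sigma/2,\sigma]$. Expand the trace. Group its terms by the largest level $\sigma$ that occurs and by the first $v\in\{0,1,2\}$ at which it occurs. Each group sums to
\[
t_{v,\sigma}=\tr(W'_{v-1}\D_vW_v^\sigma\D_{v+1}W'_{v+1}\D_{v+2}),
\]
where each $W'$ is the part of the corresponding $W$ with singular values at most $\sigma$, or at most $\sigma/2$. Let $\Pi$ and $\Pi'$ be the projections onto the ranges of $W_v^\sigma$ and its adjoint. Then
\[
|t_{v,\sigma}|\le\sigma\|W'_{v-1}\D_v\Pi\|_2\,\|\Pi'\D_{v+1}W'_{v+1}\|_2.
\]
Monotonicity of $P$ gives $\Pi\le5P_v$ and $(W'_{v-1})^*W'_{v-1}\le2\sigma^2P_v$. So the squares of the two norms are at most $10J_v(\sigma)$ and, in the same way, $10J_{v+1}(\sigma)$. For $\sigma\le\sigma_0$ we use the resulting bound
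\[
|t_{v,\sigma}|\le10\,\sigma\,J_v(\sigma)^{1/2}J_{v+1}(\sigma)^{1/2}.
\]
For $\sigma>\sigma_0$ we have $t_{0,\sigma}=0$ and $W_0'=W_0$. Since $\sigma^2\Pi\le4W_vW_v^*$ and $\sigma^2\Pi'\le4W_v^*W_v$,
\[
|t_{1,\sigma}|+|t_{2,\sigma}|\le C\big(\|W_0\D_1W_1\|_2+\|W_2\D_0W_0\|_2\big)J_2(\sigma)^{1/2}.
\]
There are at most $C\log(2\varkappa)$ such $\sigma$. By (\ref{J}), (\ref{O}) and Cauchy--Schwarz,
\[
\sumt\sum_{v,\sigma}|t_{v,\sigma}|\le C_\eps l^3\mathfrak m\,\varkappa^\eps\sigma_0.
\]
Divide by $\lambda_0\lambda_1\lambda_2=\sigma_0/(6\sqrt{n_0n_1n_2})$. As $\eps$ is arbitrary, the number of pieces in Step 1 can be absorbed.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}

We treat the two kinds of averages together. Let the kernels $K_N$ and $K_\infty$ on $\Z$ be either
\[
K_N(t)=t^{-1}\chi[0<|t|\le N],\qquad K_\infty(t)=t^{-1}\chi[t\ne0],
\]
or
\[
K_N=N^{-1}\chi_{[0,N)}-\chi_{\{0\}},\qquad K_\infty=-\chi_{\{0\}}.
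\]
They correspond to $H_N(f,g)$ and to $A_N(f,g)-fg$. Our first task is to expand them in translates of the $\theta_k$. Write $\theta_{k,s}=\theta_k(\cdot-\lfloor3^ks\rfloor)$ for $s\in\mathbb R$.

\begin{lemma}\label{kernel}
There are functions $c_k^N(s)$, for $k\ge1$ and $N\in\mathbb N\cup\{\infty\}$, such that $K_N=\sum_k\int c_k^N(s)\theta_{k,s}\,ds$ for finite $N$. With $b_k^N=c_k^N-c_k^\infty\chi[3^k\le N]$, they satisfy
\begin{gather}
|c_k^\infty(s)|\le C\langle s\rangle^{-2},\qquad\sum_{N\ge1}|c_k^{N+1}(s)-c_k^N(s)|\le C\langle s\rangle^{-1},\label{k1}\\
\sum_k|b_k^N(s)|\le C\langle s\rangle^{-1},\qquad\sum_k\int_{|s|>S}|b_k^N(s)|\,ds\le CS^{-1/2}\quad(S\ge1),\label{k2}\\
\Big|\sum_k\int b_k^N(s)\theta_{k,s}(t)\,ds\Big|\le CN(N+|t|)^{-2}.\label{k3}
\end{gather}
\end{lemma}

\begin{proof}
Identify finitely supported sequences with Laurent polynomials in $z$, so that convolution becomes multiplication. Fix a polynomial $\mathcal P$ such that $\mathcal P$ vanishes to order six at $0$ and $\mathcal P-1$ vanishes to order four at $1$. Put $q_k=\mathcal P(u_k)$, so that $q_0=\chi_{\{0\}}$. Then $q_{k-1}-q_k=u_{k-1}^6\omega_k$, where $\omega_k$ is a fixed polynomial in $u_{k-1}$ and $\kappa_k$. Thus $\|\omega_k\|_1\le C$, the support of $\omega_k$ lies in $[-C3^k,C3^k]$, and $\omega_k$ vanishes to order four at $z=1$.

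With $d=3^{k-1}$ we have $h_k=\frac d3z^{(d-1)/2}(1-z)u_{k-1}^2$. Therefore
\[
q_{k-1}-q_k=\theta_k*\rho_k,\qquad\rho_k=(3/d)^3z^{-3(d-1)/2}(1-z)^{-3}\omega_k.
\]
Division by $1-z$ amounts to taking partial sums. So $\rho_k$ has sum zero, is supported in $[-C3^k,C3^k]$, is bounded by $C3^{-k}$, and has first differences bounded by $C9^{-k}$. The same support and size bounds hold for $q_k$, which has sum one and is divisible by $u_k^2$. Since $q_k*K_N\to0$, the expansion holds with
\[
c_k^N(s)=3^k(\rho_k*K_N)(\lfloor3^ks\rfloor).
\]

The bound on $c_k^\infty$ is trivial for the second kernel. For the first, use $\sum\rho_k=0$ when $|s|$ is large, and pair $t$ with $-t$ when $|s|$ is bounded.

The difference $d_N=K_{N+1}-K_N$ has sum zero and support in $[-N-1,N+1]$. It satisfies $\|d_N\|_1\le2/N$ and $\sum_{N\ge R}|d_N(t)|\le C/\max(R,|t|)$. The last bound shows that the terms $N\ge3^k$ in (\ref{k1}) contribute at most $C/\langle s\rangle$. By the bound on the differences of $\rho_k$, each term $N<3^k$ is at most $C3^{-k}\chi[|s|\le C]$. This proves (\ref{k1}).

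Put $m=N3^{-k}$. If $m<1$, then $\sum K_N=0$ and $\sum|tK_N(t)|\le2N$ give $|b_k^N(s)|\le Cm\chi[|s|\le C]$. Now let $m\ge1$. The first differences of $K_N-K_\infty$ are at most $C/N$ at boundedly many points next to $0$ and $\pm N$, and at most $C(N+|t|)^{-2}$ elsewhere. Summation by parts gives
\[
|b_k^N(s)|\le\frac Cm\chi\big[|s|\le C\text{ or }\big||s|-m\big|\le C\big]+\frac C{(m+|s|)^2}.
\]
Summing over the geometric progression of values of $m$ gives (\ref{k2}).

Finally, the kernel in (\ref{k3}) equals $K_N-K_\infty+q_j*K_\infty$, where $3^j\le N<3^{j+1}$. For $|t|\le CN$, both $K_N-K_\infty$ and $q_j*K_\infty$ are $O(1/N)$, the latter by the argument used for $c_k^\infty$. For larger $|t|$, we have $K_N(t)=0$ and $|(q_j*K_\infty-K_\infty)(t)|\le CN/t^2$.
\end{proof}

For finitely supported $F,G$ on $\Z^2$, define
\[
\mathcal T_N(F,G)(m_1,m_2)=\sum_tK_N(t)F(m_1+t,m_2)G(m_1,m_2+t).
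\]

\begin{theorem}\label{disc}
If $p_3>1$ and $r>2$, then $\|\mathcal V_r(\mathcal T_N(F,G))\|_{p_3}\le C_r\|F\|_{p_1}\|G\|_{p_2}$. If $p_3=1$, then $\|\sup_N|\mathcal T_N(F,G)|\|_{\ell^{1,\infty}}\le C\|F\|_{p_1}\|G\|_{p_2}$.
\end{theorem}

\begin{proof}
Substitute $x_0=m_1+m_2+t$, $x_1=-m_2$, $x_2=-m_1$. After composing $F$ and $G$ with bijections of $\Z^2$, we may write
\[
\mathcal T_N(\zeta)=\sum_{x_0}F(x_0,x_1)G(x_2,x_0)K_N(x_0+x_1+x_2),\qquad\zeta=(x_1,x_2).
\]
For fixed $s$ we shall apply Theorem \ref{model} with $\tau_k=\lfloor3^ks\rfloor$ and $l\le C\log(2+|s|)$. All arrays are set equal to zero at $k=0$.

\emph{Part (i): $p_3>1$.} Let $\mathcal S_n$ be the supremum of $\sum_{i=1}^n|\mathcal T_{N_i}-\mathcal T_{N_{i-1}}|$ over $N_0\le\dots\le N_n$. We claim that for all small $\eps>0$,
\begin{equation}\label{count}
\|\mathcal S_n\|_{p_3}\le C_\eps n^{1/2+\eps}\|F\|_{p_1}\|G\|_{p_2}.
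\end{equation}
It suffices to bound the bilinear operator $\mathcal L=\sum_i\eta_i(\mathcal T_{N_i}-\mathcal T_{N_{i-1}})$, uniformly over all choices of $N_0(\zeta)\le\dots\le N_n(\zeta)$ and $|\eta_i(\zeta)|=1$. By Lemma \ref{kernel}, the coefficient of $\theta_{k,s}$ in its kernel is $c_k^\infty(s)a_k(\zeta)+b_k(s,\zeta)$, where
\[
a_k=\sum_i\eta_i\chi[N_{i-1}<3^k\le N_i],\qquad b_k=\sum_i\eta_i(b_k^{N_i}-b_k^{N_{i-1}}).
\]
We have $|a_k|\le1$ and $\sum_k|a_k-a_{k-1}|\le2n$. By (\ref{k1}), $|b_k|\le C/\langle s\rangle$, and by (\ref{k2}), $\sum_k|b_k|\le Cn/\langle s\rangle$.

Suppose first that $|F|\le\chi_{E_0}$, $|H|\le\chi_{E_1}$ and $|G|\le\chi_{E_2}$. Let $\mathfrak m$ and $\varkappa\mathfrak m$ be the least and the greatest of the $|E_v|$. Apply Theorem \ref{model} with one-point fibers, $F_k^0=F$ and $F_k^2=G$. For $F^1_k$ take first $Ha_k$, and then, when $|s|\le S$, the array $c\langle s\rangle Hb_k(s,\cdot)$. Estimate the terms $b_k$ with $|s|>S$ by (\ref{k2}) and $\|\theta_k\|_1\le1$. This gives
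\[
\Big|\sum_\zeta H\,\mathcal L(F,G)\Big|\le C_\eps\sqrt n\,\mathfrak m\varkappa^{\eps/2}\log^4S+Cn\varkappa\mathfrak mS^{-1/2}.
\]
With $S=(2n\varkappa)^2$, the right side is at most $C_\eps n^{1/2+\eps}\mathfrak m\varkappa^\eps$.

For general finitely supported $F,H,G$, use the exponents $(s_0,s_1,s_2)=(p_1,p_3',p_2)$, whose reciprocals add up to $1$. Rank the values of each function by decreasing modulus, and split it into pieces with ranks in $[2^j,2^{j+1})$, $j\ge0$. If $\alpha_{v,j}$ is the supremum norm of such a piece, then $\sum_j2^j\alpha_{v,j}^{s_v}$ is at most twice the $s_v$-th power of the norm of that function. For $2\eps\le\min_v1/s_v$, the pieces $j_0,j_1,j_2$ contribute at most
\[
C_\eps n^{1/2+\eps}\,2^{-\eps(\max j_v-\min j_v)}\prod_v2^{j_v/s_v}\alpha_{v,j_v}.
\]
Apply H\"older's inequality with the differences of the $j_v$ fixed, and then sum over these differences. By duality we obtain (\ref{count}).

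The $m$-th largest increment along any increasing sequence is at most $\mathcal S_{2m}/m$. Hence $\mathcal V_r\le\sum_{j\ge0}2^{j/r-j}\mathcal S_{2^{j+1}}$. For $r>2$, (\ref{count}) makes this series converge in $\ell^{p_3}$.

\emph{Part (ii): $p_3=1$.} Let $E\subset\Z^2$ be finite and nonempty, and normalize $F,G$ so that $\|F\|_{p_1}^{p_1}=\|G\|_{p_2}^{p_2}=c|E|$, with $c\le\frac12$ small. It suffices to find $E_1\subset E$ with $|E_1|\ge|E|/2$ and $\sum_{E_1}\sup_N|\mathcal T_N|\le C|E|$. Indeed, the weak type bound then follows by homogeneity, on taking $E$ inside a level set. Let $E_1$ consist of those $\zeta\in E$ for which
\begin{equation}\label{HL}
\sup_{R\ge0}\frac1{2R+1}\sum_{|x_0+x_1+x_2|\le R}\big(|F(x_0,x_1)|^{p_1}+|G(x_2,x_0)|^{p_2}\big)\le1,
\end{equation}
the sum being over $x_0$. By the Hardy--Littlewood inequality, $|E_1|\ge|E|/2$ when $c$ is small.

Choose $N(\zeta)$ arbitrarily, and let $|H|\le\chi_{E_1}$. Since $|FG|\le|F|^{p_1}+|G|^{p_2}$, (\ref{HL}) shows that the kernel (\ref{k3}) contributes at most $C$ at each point of $E_1$. The rest of $\sum H\mathcal T_{N(\zeta)}$ is $\int\sum_kc_k^\infty(s)\Lambda_k\,ds$, where $\Lambda_k$ is formed from $F$, $F^1_k=H\chi[3^k\le N(\zeta)]$ and $G$. By (\ref{k1}), it remains to prove
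\begin{equation}\label{weak}
\sum_k|\Lambda_k|\le C\langle s\rangle^{1/2}|E|.
\end{equation}

For $i\in\Z$, put $F_i=2^{-i/p_1}F\chi[2^{i-1}<|F|^{p_1}\le2^i]$, and define $G_i$ likewise with $p_2$. Then
\[
FG=\sum_{d\in\Z}2^{d/p_2}\sum_{i\in\Z}2^iF_iG_{i+d}.
\]
Fix $d\ge0$; the case $d<0$ follows by exchanging the roles of $F$ and $G$. Let $\Gamma=C_1\langle s\rangle$, with $C_1$ large. Take $\X_0=\Z\times\Z$, where the point $i$ of the fiber has mass $2^i/\Gamma$, and keep one-point fibers for $x_1$ and $x_2$. Put
\[
F^0((x_0,i),x_1)=F_i(x_0,x_1),\qquad F^2(x_2,(x_0,i))=G_{i+d}(x_2,x_0).
\]
These functions are bounded by $1$, and their supports satisfy $|E_0|\le|E|/\Gamma$ and $|E_2|\le2^{-d}|E|/\Gamma$. The contribution of $d$ to $\Lambda_k$ is $\Gamma2^{d/p_2}$ times the corresponding fibered form.

Suppose that $\zeta\in E_1$ and $\theta_{k,s}(x_0+x_1+x_2)\ne0$. Every triadic interval $I\ni x_0$ of level $j\ge k$ lies within $C\langle s\rangle3^j$ of $-x_1-x_2$. By (\ref{HL}), the sections of $E_0$ and $E_2$ over $I$ have measure at most $C\langle s\rangle3^j/\Gamma\le3^j$. So the form is unchanged if we replace $F^v$ by $F^v\chi_{E_v^{(k)}}$ for $v=0,2$. These are arrays with $n_v=1$, and $n_1=2$. By Theorem \ref{model}, the contribution of $d$ to (\ref{weak}) is at most
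\[
C_\eps l^3\,\Gamma2^{d/p_2}(2^{-d}/\Gamma)^{1-\eps}|E|=C_\eps l^3\,\Gamma^\eps2^{-d(1/p_1-\eps)}|E|.
\]
For small $\eps$, summation over $d$ proves (\ref{weak}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use Calder\'on's transference argument \cite{Cal}, adapted to isometries as in \cite{BD}. Fix $N_0$. Let $\Delta$ be the $r$-variation (if $p_3>1$) or the maximum modulus (if $p_3=1$) of $\sum_tK_N(t)(U^tf)(V^tg)$ over $N\le N_0$. For $m\in\Z^2$ the operator $W_m=U^{m_1}V^{m_2}$ is admissible. Write $W_m=\vartheta_m\Phi_m$ as in Proposition \ref{lamperti}. Since $\Phi_m$ is multiplicative and $UV=VU$,
\[
\vartheta_m^2\,\Phi_m\big((U^tf)(V^tg)\big)=(W_{(m_1+t,m_2)}f)\,(W_{(m_1,m_2+t)}g).
\]
For $J\in\mathbb N$ and $\omega\in\Omega$, let $F_\omega(m)=(W_mf)(\omega)$ and $G_\omega(m)=(W_mg)(\omega)$ when $|m_1|,|m_2|\le J+N_0$, and let both be zero otherwise. For $|m_1|,|m_2|\le J$ and almost every $\omega$, the number $\Phi_m(\Delta)(\omega)$ is the variation, or maximum modulus, of $\mathcal T_N(F_\omega,G_\omega)(m)$ over $N\le N_0$. Each $\Phi_m(\Delta)$ has the same distribution as $\Delta$. For $p_3>1$, Theorem \ref{disc} and H\"older's inequality therefore give
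\begin{align*}
(2J+1)^2\|\Delta\|_{p_3}^{p_3}&\le C_r\int_\Omega\|F_\omega\|_{p_1}^{p_3}\|G_\omega\|_{p_2}^{p_3}\,d\mu\\
&\le C_r(2J+2N_0+1)^2\|f\|_{p_1}^{p_3}\|g\|_{p_2}^{p_3}.
\end{align*}
For $p_3=1$ the same computation applies with $\lambda\,\mu\{\Delta>\lambda\}$ in place of $\|\Delta\|_{p_3}^{p_3}$. Letting $J\to\infty$ and then $N_0\to\infty$ proves the inequalities in (a) and (b).

A sequence of finite $r$-variation converges, and it is dominated by its variation plus the modulus of its first term. This gives a.e.\ and norm convergence when $p_3>1$. In particular, we have a.e.\ convergence for integrable simple $f,g$. These are dense in $L^{p_1}$ and $L^{p_2}$, so (b) and bilinearity extend a.e.\ convergence to $p_3=1$.

For (c), let $U=V$ be the shift on $(0,1)^{\Z}$ with product Lebesgue measure. Put $f(\omega)=\omega_0^{-p_3/p_1}$ and $g(\omega)=\omega_0^{-p_3/p_2}$. Since $p_3<1$, we have $f\in L^{p_1}$ and $g\in L^{p_2}$, while $fg=1/\omega_0$ is not integrable. The strong law of large numbers gives $A_N(f,g)\to\infty$ a.e. The events $\{\omega_N<1/(N+2),\ \omega_{-N}>1/2\}$ are independent, and their probabilities have infinite sum. So almost surely infinitely many of them occur, and on each of them $H_N(f,g)-H_{N-1}(f,g)>1$.
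\end{proof}

\begin{remark}\rm
The ergodic averages involve only $t\ge0$. For commuting measure-preserving transformations $T,S$ that are not invertible, take $W_m$ to be composition with $T^{m_1}S^{m_2}$ and use only $m_1,m_2\ge0$. The same proof then gives the assertions about $A_N$ for $p_3\ge1$.
\end{remark}

\section{The Continuous Variable Version of Theorem \ref{main}}\label{flows}

Let $\{U_t\}$ and $\{V_t\}$ be one-parameter groups of admissible operators that commute with each other. We assume that they are strongly continuous on $L^p(\mu)$ for $1\le p<\infty$, and that $(U_tf)(\omega)$ and $(V_tg)(\omega)$ have jointly measurable versions. Let $p_3\ge1$, $f\in L^{p_1}(\mu)$ and $g\in L^{p_2}(\mu)$. The product $\varphi(t)=(U_tf)(V_tg)$ is continuous as a map into $L^{p_3}(\mu)$, and is locally integrable in $t$ at almost every point. For $R>0$ put
\[
\mathbb A_R=\frac1R\int_0^R\varphi(t)\,dt,\qquad\mathbb H_R=\int_1^R\frac{\varphi(t)-\varphi(-t)}t\,dt.
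\]
Thus $\mathbb H_R-\mathbb H_\eps=\int_{\eps\le|t|\le R}\varphi(t)\,dt/t$ for $\eps<R$.

\begin{theorem}\label{cont}
The inequalities (a) and (b) of Theorem \ref{main} hold for $\mathbb A_R$ and $\mathbb H_R$, with $R$ ranging over $(0,\infty)$. Both families have limits a.e.\ as $R\to0$ and as $R\to\infty$. If $p_3>1$, these limits also exist in $L^{p_3}(\mu)$.
\end{theorem}

\begin{proof}
Form the discrete averages with $U_\eta$ and $V_\eta$. As $\eta\to0$, the Riemann sums $A_{\lfloor R/\eta\rfloor}$ and $H_{\lfloor R/\eta\rfloor}-H_{\lfloor1/\eta\rfloor}$ converge in $L^{p_3}$ to $\mathbb A_R$ and $\mathbb H_R$. The constants in Theorem \ref{main} do not depend on $\eta$. So the inequalities hold when $R$ ranges over any finite set. Monotone convergence extends them to rational $R$, and a.e.\ continuity in $R$ extends them to all $R$. Convergence follows as in the discrete case.
\end{proof}

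We end with the Euclidean case.

\begin{example}\rm
On $\mathbb R^2$, let $U_t$ and $V_t$ be the translations in the two coordinate directions. Theorem \ref{cont} then concerns the truncated triangular Hilbert transforms
\[
\int_{\eps\le|t|\le R}f(x+t,y)\,g(x,y+t)\,\frac{dt}t.
\]
For $r>2$, their $r$-variation is bounded from $L^{p_1}\times L^{p_2}$ to $L^{p_3}$ whenever $p_3>1$. Their supremum is bounded from $L^p\times L^{p'}$ to $L^{1,\infty}$ for $1<p<\infty$. In particular, the principal value exists a.e.\ for all $f,g\in L^2(\mathbb R^2)$.
\end{example}

\end{document}
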